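# Optimal bounds for the second closed geodesic, and four closed geodesics on bumpy Finsler spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\le Df_0$ be a Finsler metric on $S^n$, $n\ge3$, where $f_0$ is the round metric. Suppose that the closed geodesics of length $\le2\pi D$ are non-degenerate. We show that two distinct ones have Morse index $\le n+1$. Both bounds are optimal. We also show that every bumpy Finsler metric on $S^n$, $n\ge 3$, has at least four prime closed geodesics, with no assumption on indices or curvature. This proves Anosov's conjecture for bumpy metrics on $S^3$ and $S^4$.

## 1. Introduction

Throughout, $n\ge3$ and $f$ is a Finsler metric on $S^n$, not assumed reversible. We write $f_0$ for the round metric of curvature $1$, and $D$ for a number with $f\le Df_0$. Two closed geodesics are *distinct* if they are not, up to a shift of parameter, iterates of the same prime closed geodesic. The metric is *bumpy* if all closed geodesics, iterates included, are non-degenerate.

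Katok's bumpy metrics have exactly
$$A_n=2\lfloor (n+1)/2\rfloor$$
prime closed geodesics [Zi]. Anosov conjectured that every Finsler metric on $S^n$ has at least this many.

### Known results

*Short geodesics.* Let $n=2m-1$, let $p_m$ be the least prime not dividing $m(m-1)$, and let $D$ be the least number with $D^{-1}f_0\le f\le Df_0$. Suppose that the closed geodesics of length $\le2\pi p_mD^3$ are non-degenerate. Rademacher [R3] proved that two distinct ones then have index at most $4p_m(m-1)+2$. This bound is at least $6n-4$. Without curvature assumptions, I know of no improvement and of no version for even $n$.

*Multiplicity.* A bumpy metric has two prime closed geodesics (Duan–Long [DL1], Rademacher [R2]). In dimensions $2$, $3$ and $4$ this holds for all Finsler metrics [BL, LD, DL2]. To my knowledge, all larger bounds for bumpy metrics need further hypotheses.

- Duan–Long–Wang [DLW] obtain $A_n$ if no closed geodesic has index $0$ ($n$ even), or index $0$ or $1$ ($n$ odd).
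- For odd $n$ and no closed geodesic of index $0$, Duan–Qi ($n=3$) and Duan–Xie obtain $(n+5)/2$; see [LQ].
- Abreu–Macarini [AM] obtain $A_n$ if all mean indices are non-zero and some $j\ge0$ with $j\equiv n \pmod 2$ is not the index of a good closed geodesic.

Here an iterate $c^r$ of a prime closed geodesic $c$ is *good* if $\operatorname{ind}c^r\equiv\operatorname{ind}c\pmod 2$, and *bad* otherwise.

### New results

**Theorem A.** *Let $n\ge3$ and $f\le Df_0$. Suppose that all closed geodesics of length $\le2\pi D$ are non-degenerate. Then there are distinct prime closed geodesics $c_1,c_2$, both of length $\le 2\pi D$, with*
$$\operatorname{ind}c_1\le n-1,\qquad \operatorname{ind}c_2\le n+1 .$$

By [R3, Theorem 1.2], the conclusion holds on an open and dense set of metrics. On $S^3$ the index bound of [R3] drops from $14$ to $4$, and the length bound from $6\pi D^3$ to $2\pi D$.

The bounds are optimal. All indices of a bumpy Katok metric have the parity of $n-1$ [Zi], so its Morse inequalities (2.2) are equalities. It therefore has only one closed geodesic of index $\le n$. Such metrics converge to $f_0$, with all prime lengths tending to $2\pi$, so the constant $2\pi$ cannot be lowered. For $n=2$ the theorem is false [R3, §1].

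**Theorem B.** *Let $f$ be a bumpy Finsler metric on $S^n$, $n\ge3$.*

1. *There are at least four prime closed geodesics. This is optimal for $n=3,4$.*
2. *If $n\ge5$ is odd and no closed geodesic has index $0$, there are at least $(n+7)/2$. This is optimal for $n=5$.*

Theorem B follows from a structure theorem. Let $M_j$ be the number of good closed geodesics of index $j$, counted up to shift of parameter. Let $b_j=\dim H_j^{S^1}(\Lambda,S^n;\mathbb Q)$, where $\Lambda$ is the free loop space.

**Theorem C.** *Suppose that $f$ is bumpy and has finitely many prime closed geodesics. Then all mean indices are positive, and there is an integer $m\ge0$ such that*
$$M_j=b_j+m\qquad\text{for all } j\ge n .$$

I do not remove the non-degeneracy assumption, and I do not prove the unconditional bound $A_n$ for $n\ge5$.

### Sources of ideas

The use of divisibility by the multiplicity of an iterate comes from [R3]. Lemma 3.2 is a case of the level products of Goresky–Hingston [GH].

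Proposition 4.1 and its two-parameter cutting argument appear in Chen–Deng–Zhang [CDZ], for Riemannian metrics and $\mathbb F_2$ coefficients. They credit their strategy to a September 2026 preprint of OpenAI. I give a full proof, since I need Finsler metrics and odd primes.

Combining a Smith inequality with an upper bound for filtered homology follows Çineli–Ginzburg–Gürel [CGG] and [CDZ]. Lemma 6.1 is a form of the common index jump theorem [LZ, DLW].

## 2. Preliminaries

Let $\Lambda$ be the space of $H^1$ loops, $\ell$ the $f$-length, and $\Lambda^t=\{\ell<t\}$. The same superscript is used for spaces of paths. We write $\Lambda^{t+}$ for $\Lambda^{t+\varepsilon}$ with $\varepsilon>0$ sufficiently small.

The group $G=S^1$ acts by rotation, and its fixed set is the set $S^n$ of constant loops. Its subgroup of order $r$ is $C_r$. Iteration identifies $\Lambda^{t/p}$ with the $C_p$-fixed set of $\Lambda^t$. Borel homology and cohomology are written $H^G$ and $H_G$. The action defines $\Delta:H_j(\Lambda^t)\to H_{j+1}(\Lambda^t)$, whose image maps to zero in $H^G_{j+1}(\Lambda^t)$.

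We use the following known facts.

**Morse theory** [R1]. By reparametrization, $\Lambda^t$ is weakly equivalent to the corresponding sublevel set of the energy. Passing a non-degenerate $c^r$, with $c$ prime and $i=\operatorname{ind}c^r$, attaches the negative disc bundle $G\times_{C_r}D^i$ equivariantly. For $p\mid r$, the $C_p$-fixed part of $D^i$ is the iterated negative disc of $c^{r/p}$.

A good $c^r$ has local homology of rank one in degrees $i$ and $i+1$, and local equivariant homology $H_{*-i}(BC_r)$. For a bad $c^r$ both vanish if $2$ is invertible.

The local class in degree $i$ is represented by any smooth $i$-parameter family of piecewise smooth loops on which $\ell$ has a non-degenerate maximum at $c^r$. We also call such a family a negative disc.

**Iteration** [Bo; Lo, Theorem 8.3.1]. We have $\operatorname{ind}c^r\ge\operatorname{ind}c$ and $\operatorname{ind}c^{r+2}\equiv\operatorname{ind}c^r \pmod 2$. If the mean index $\hat\imath(c)$ is zero, all iterates have index zero. If all iterates are non-degenerate, there are irrational numbers $\theta_1,\dots,\theta_e$, with $e\le n-1$, such that
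$$\operatorname{ind}c^r=r\,\hat\imath(c)+\sum_{l=1}^e\bigl(1-2\{r\theta_l\}\bigr).\tag{2.1}$$

**Homology of $\Lambda$** [Me, R1]. Let $\mathcal K$ be the set of positive integers if $n$ is odd, and the set of odd positive integers if $n$ is even. The module $H_*(\Lambda;\mathbb Z[\frac12])$ is free. It has one generator in each of the degrees $0$, $k(n-1)$ and $k(n-1)+1$, for $k\in\mathcal K$.

The generator in degree $k(n-1)$ comes from the based loop space. The operator $\Delta$ sends it to $\pm k$ times the generator in the next degree.

Put $\beta_j=1$ for $j\in(n-1)\mathcal K$, and $\beta_j=0$ otherwise. Then $b_j=\beta_j+1$ for $j=n+1,n+3,\dots$, and $b_j=\beta_j$ for all other $j$. If $f$ is bumpy and all $M_j$ are finite, the Morse inequalities read
$$M_j=b_j+q_j+q_{j-1},\qquad q_j\ge0,\quad q_{-1}=0.\tag{2.2}$$

**Loop product** [CS, GH]. We use it only over $\mathbb F_2$. The product
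$$*:H_i(\Lambda^s)\otimes H_j(\Lambda^t)\to H_{i+j-n}(\Lambda^{s+t})$$
is associative and commutative, with unit $[S^n]$. It has a relative version compatible with boundary maps. It satisfies the Batalin–Vilkovisky identity
$$\Delta(abc)=\Delta(ab)c+\Delta(ac)b+\Delta(bc)a+\Delta(a)bc+\Delta(b)ac+\Delta(c)ab.\tag{2.3}$$
These identities hold in the sublevel set given by the sum of the levels of the inputs. Indeed, the homotopies that prove them run through loops which traverse each input exactly once, in its given direction.

**Resonance** [HR, Theorem 1.1]. For each Finsler metric on $S^n$, $n\ge3$, and each coefficient field, there are $\mu>0$ and $C$ with the following property. For every non-zero class in $H_j(\Lambda)$, the infimum of the levels at which it is represented lies within $C$ of $j\mu/(n-1)$.

For $y\ne-x$, let $[x,y]$ be the shortest round arc from $x$ to $y$. Its $f$-length is at most $\pi D$.

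**Lemma 2.1.** *Let $i\le n-2$. Every map $(D^i,\partial D^i)\to(\Lambda^t,S^n)$ can be deformed into $S^n$ within $\Lambda^{t+\pi D}$, relative to the boundary and keeping initial points fixed.*

*Proof.* Since $i+1<n$, after a small perturbation no loop $\gamma$ of the family meets $-\gamma(0)$. Use the loops $\gamma|_{[0,s]}\cdot[\gamma(s),\gamma(0)]$ for $0\le s\le1$. ∎

## 3. Proof of Theorem A

Put $X=\Lambda^{2\pi D+}$. It contains finitely many critical circles, all non-degenerate and of length $\le2\pi D$.

**Lemma 3.1.** *There is $y\in H_{n-1}(X;\mathbb Z)$ with $\Delta y=[S^n]$. In particular, $[S^n]$ vanishes in $H_n^G(X)$ with any coefficients.*

*Proof.* Consider the $S^{n-1}$-family of loops which run from a pole to its antipode along a variable meridian, and return along a fixed meridian. Let $y$ be its class.

The round sublevel set just above $2\pi$ lies in $X$. It is obtained from $S^n$ by attaching an $(n-1)$-disc bundle over the unit tangent bundle, which is simply connected because $n\ge3$. Its $n$-th homology is therefore generated by $[S^n]$.

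Evaluation at time $0$ has degree $\pm1$ on the rotated family. Hence $\Delta y=[S^n]$ for a suitable orientation. ∎

The class $y$ is non-zero in $H_{n-1}(\Lambda;\mathbb Q)$. This group equals $H^G_{n-1}(\Lambda,S^n;\mathbb Q)$, since $(\Lambda,S^n)$ is $(n-2)$-connected. So $X$ contains a good closed geodesic $c^{r_0}$ of index $n-1$, with $c$ prime. We take $c_1=c$.

A prime closed geodesic has length and index at most those of its iterates. It therefore suffices to refute the following assumption.

> Every closed geodesic in $X$ of index $\le n+1$ is an iterate of $c$.

Under this assumption the other closed geodesics contribute cells of dimension $\ge n+2$. They do not change ordinary or equivariant homology in degrees $\le n$, and they create none in degree $n+1$.

Put $L=\ell(c)$, $i_r=\operatorname{ind}c^r$ and $X_r=\Lambda^{rL+}$. We consider only $r$ with $rL\le2\pi D$.

### Step 1: $i_1=n-1$

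Suppose that $i_1<n-1$. Then $r_0\ge2$, so $L\le\pi D$. The pair $(\Lambda^L,S^n)$ is $(n+1)$-connected, so the negative disc of $c$ extends to a disc in $X_1$ with boundary in $S^n$.

The class of this disc in $H^G_{i_1}(X_1,S^n;\mathbb Q)$ is non-zero. It stays non-zero in $X$, because no good iterate of $c$ has index $i_1+1$. But Lemma 2.1 kills it in $\Lambda^{(L+\pi D)+}\subset X$. This contradiction shows that $i_1=n-1$.

Since $\pi_{n-2}(\Lambda^L)=0$, the negative disc of $c$ closes up to a map $\sigma:S^{n-1}\to X_1$. It takes the value $c$ at one point $a_0$, and has length $<L$ elsewhere. Put
$$\sigma_r(a)=\sigma(a)^r,\qquad x_r=[\sigma_r],\qquad x=x_1,\qquad z=\Delta x .$$

### Step 2: two local computations

Let $e_r\in H_{i_r}(X_r,\Lambda^{rL};\mathbb F_2)$ be the class of a negative disc of $c^r$.

**Lemma 3.2.** *We have $i_{r+1}\ge i_r$. If equality holds, then $z*e_r=e_{r+1}$.*

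*Proof.* We may assume that $c(0)$ is not a multiple point of $c$. Indeed, pairs of times at which $c$ meets itself with independent velocities form a countable set. If every point were multiple, the pairs with opposite velocities would define a fixed-point-free, orientation-reversing homeomorphism of the circle. This is impossible.

Let $V_1$ and $V_r$ be the tangent spaces of the negative discs of $c$ and $c^r$. Put
$$V'=\{(\xi,\eta)\in V_1\oplus V_r:\ \xi(0)-\eta(0)\in\mathbb R\dot c(0)\}.$$
Since $\dim V_1=n-1$, we have $\dim V'\ge i_r$. Concatenating normal components embeds $V'$ in the space of variations of $c^{r+1}$. The second variation of length is negative definite on the image. Hence $i_{r+1}\ge\dim V'\ge i_r$.

Suppose that equality holds. The class $z$ is represented by the rotated family $G\times S^{n-1}$. Since $\dim V'=i_r$, the initial-point maps of this family and of the negative disc $D^{i_r}$ are transverse at $((0,a_0),0)$.

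Near this point, their fibre product concatenates to a negative disc of $c^{r+1}$. All other points of the fibre product give loops of length $<(r+1)L$, by the choice of $c(0)$. A small perturbation away from this point achieves transversality and preserves this property. Thus $z*e_r=e_{r+1}$. ∎

**Lemma 3.3.**

(a) *If $i_r=n-1$, the inclusion $\Lambda^{rL}\subset X_r$ is injective on $H_j$ and on $H_j^G$ for $j\le n$.*

(b) *Let $p$ be a prime dividing $r$. If $i_r=n+1$ and $i_{r/p}=n-1$, this inclusion is injective on $H_n^G(\,\cdot\,;\mathbb F_p)$.*

*Proof.* (a) Near $a_0$, the family $\sigma_r$ is a negative disc of $c^r$. So the equivariant map $G/C_r\times S^{n-1}\to X_r$ realizes all ordinary and equivariant local classes of $c^r$ by absolute cycles.

(b) The group $H^G_{n+1}(X_r,\Lambda^{rL};\mathbb F_p)$ is one-dimensional. It is detected by the equivariant Thom class of the negative bundle. As a representation of $C_p$, the negative space is $\mathbb R^{n-1}\oplus W$, where $\dim W=2$ and $W^{C_p}=0$. Thus the Euler class $e(W)\in H^2(BC_p;\mathbb F_p)$ is non-zero.

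Since $\sigma_r$ takes values in the $C_p$-fixed set, it defines a map from $S^{n-1}\times BC_p$ to the Borel construction of $X_r$. The Thom class pulls back to the product of the generator of $H^{n-1}(S^{n-1})$ with $\pm e(W)$. This product is non-zero.

Hence $H^G_{n+1}(X_r)\to H^G_{n+1}(X_r,\Lambda^{rL})$ is onto, and the following boundary map vanishes. ∎

### Step 3: at least two iterates have index $n+1$

By Lemma 3.2, the set $S=\{r:\ i_r=n+1\}$ is an interval of integers.

- If $i_2\equiv i_1\pmod2$, no iterate has index $n$.
- Otherwise the $i_r$ are strictly increasing. Then $S\subset\{3\}$, and only the bad iterate $c^2$ can have index $n$.

Suppose that $|S|\le1$. Take $p=3$ if $S$ is empty, and a prime $p\mid s$ if $S=\{s\}$. If an iterate of index $n$ exists, then $p=3$, so it contributes nothing over $\mathbb F_p$.

Lemma 3.3 now shows that $H_n^G(S^n;\mathbb F_p)\to H_n^G(X;\mathbb F_p)$ is injective. This contradicts Lemma 3.1.

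Thus $S=\{s,\dots,s'\}$ with $2\le s<s'$, and $i_r=n-1$ for $r<s$.

### Step 4: the contradiction

From now on in this section the coefficients are $\mathbb F_2$. Put $V=H_{n-1}(X)$. Then $V=H_{n-1}(X_r)$ for $r\ge s-1$. By Lemma 3.3(a), the classes $x_1,\dots,x_{s-1}$ form a basis of $V$. By Lemma 3.2, so do
$$x,\ z*x,\ \dots,\ z^{s-2}*x .$$

We also have
$$H_n(X)=H_n(X_{s-1})/\langle h_s,\dots,h_{s'}\rangle,$$
where $h_r$ is a lift of $\partial e_r\in H_n(\Lambda^{rL})=H_n(X_{r-1})$. Lemma 3.2 gives $\partial e_{r+1}=z*\partial e_r$ for $s\le r<s'$. So we can choose the lifts inductively with
$$h_{r+1}=z*h_r\quad\text{in }H_n(X_s).\tag{3.1}$$

*The case $s=2$.* Here $V$ is spanned by $x$, so $y=x$. Therefore $z=[S^n]\neq0$ in $H_n(X)$.

The group $H_n(X_1)$ has basis $[S^n],z$. The kernel of its map to $H_n^G(X_1)$ is spanned by $z$. By Lemma 3.3(b) with $p=2$, the class $h_2$ lies in this kernel. Since $z$ survives in $X$, we get $h_2=0$.

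Then all $h_r$ vanish by (3.1). So $z\ne[S^n]$ in $H_n(X)$, a contradiction.

*The case $s\ge3$.* Since $s+1\le s'$, all products of level at most $(s+1)L$ take place in $X$. Define
$$T:V\to V,\quad Tv=z*v,\qquad\qquad \phi:H_n(X_s)\to V,\quad \phi(w)=x*w .$$
For $w\in H_n(X_{s-1})$, associativity and commutativity give
$$\phi(z*w)=T\phi(w).\tag{3.2}$$

The class $h_s$ vanishes in $H_n(X_s)$. By (3.1) and (3.2), $\phi(h_r)=0$ for all $r\in S$. Hence $\phi$ descends to $H_n(X)$. Since $H_n(X_{s-1})\to H_n(X_s)$ is onto, (3.2) then holds for all $w\in H_n(X_s)$.

Put $B=\phi\circ\Delta:V\to V$. Then
$$By=x,\qquad Bx=Tx .$$
The space $X_2$ has no cells of dimension $n+1$, so $\Delta(z^2)=0$. For $v\in H_{n-1}(X_{s-1})$, identity (2.3) therefore gives
$$\Delta(z^2*v)=z^2*\Delta v\quad\text{in }H_n(X_{s+1}).$$
Applying (3.2) twice yields $BT^2=T^2B$.

The image of $B$ thus contains every $T^kx$. So $B$ is onto, and hence injective. But $x_2\ne0$, while $\Delta x_2=0$, because the rotated family of $\sigma_2$ factors through the double covering $G\to G/C_2$. This contradiction proves Theorem A. ∎

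## 4. Uniform filling

In this section $f$ is any Finsler metric and the coefficients lie in any field. The symbol $O(1)$ denotes a quantity bounded in terms of $D$ alone.

**Proposition 4.1.** *A class in $H_*(\Lambda^t)$ which vanishes in $H_*(\Lambda)$ already vanishes in $H_*(\Lambda^{t+O(1)})$.*

*Proof.* Fix antipodal points $o,o'$. Let $P_{xy}$ be the space of paths from $x$ to $y$, and put $\Omega=P_{oo}$. Concatenation with a fixed meridian and its reverse gives homotopy equivalences between the four spaces $P_{xy}$ with $x,y\in\{o,o'\}$. These maps and the homotopies add $O(1)$ to lengths.

The Pontryagin ring $H_*(\Omega)$ is polynomial on a class $v$ of degree $n-1$. Let $\lambda_k$ be the infimum of the levels at which $v^k$ is represented. Then $\lambda_k\le\lambda_{k-1}+2\pi D$.

**Cutting a loop.** Let $b\in H_j(P_{xx}^t)$. Pull back the generator of $H^n(S^n,S^n\setminus\{-x\})$ by $(\gamma,s)\mapsto\gamma(s)$, and cap it with $b\times[0,1]$. This gives a class
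$$\kappa(b)\in H_{j-n+1}\bigl(\{(\gamma,s):\gamma(s)\ne x\}\bigr).$$
Put $\chi(\gamma,s)=\gamma|_{[0,s]}\cdot[\gamma(s),-x]$.

Let $\mathcal P$ be the contractible space of paths starting at $x$. On unfiltered homology of degree $j>0$, the map $\chi_*\kappa$ is, up to sign, the composite of the boundary and Thom isomorphisms
$$H_j(P_{xx})\cong H_{j+1}(\mathcal P,P_{xx})\cong H_{j-n+1}(P_{x,-x}).$$
Since $\chi$ adds at most $\pi D$ to lengths, we conclude that $\lambda_{k-1}=\lambda_k+O(1)$.

**Based loops.** We first prove the proposition for $\Omega$. Let $a\in H_j(\Omega^t)$ vanish in $H_j(\Omega)$. If $j=0$, use Lemma 2.1. Otherwise choose $k\ge1$ with
$$(k-1)(n-1)<j\le k(n-1).$$
Choose classes
$$b\in H_{k(n-1)}(P_{o'o'}^{t'}),\qquad \omega\in H^{(k-1)(n-1)}(P_{o'o},P_{o'o}^{\lambda})$$
whose images in the homology and cohomology of the full spaces are non-zero. We can do so with both $t'$ and $\lambda$ equal to $\lambda_k+O(1)$.

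Let $W\subset\Omega^t\times P_{o'o'}^{t'}\times[0,1]^2$ be the open set of all $(\alpha,\beta,s,s')$ with $\alpha(s)\ne-\beta(s')$. On $W$ we exchange the tails of the two loops:
$$\Phi_1=\alpha|_{[0,s]}\cdot[\alpha(s),\beta(s')]\cdot\beta|_{[s',1]},\qquad
\Phi_2=\beta|_{[0,s']}\cdot[\beta(s'),\alpha(s)]\cdot\alpha|_{[s,1]}.$$
Each piece is given a fixed time slot. We have $\ell(\Phi_1)+\ell(\Phi_2)<t+t'+2\pi D$.

Apply the following three operations to the null-homologous class $a\times b\times\partial[0,1]^2$.

1. Cap with the pullback, under $(\alpha(s),\beta(s'))$, of the Thom class of the diagonal. The result is a class in $W$.
2. Cap with $\Phi_2^*\omega$. By excision, the result is a class in $W\cap\{\ell(\Phi_2)>\lambda-1\}$.
3. Push forward by $\Phi_1$. The result lies in $H_j(P_{oo'}^{t+O(1)})$.

The final class is zero. No point of $W$ lies over a corner of the square, so this class is a sum of four terms, one for each side. After the first operation, the sides $s=0,1$ carry $\pm a\times\kappa(b)$, and the sides $s'=0,1$ carry $\pm\kappa(a)\times b$.

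- On $s=0$, the map $\Phi_1$ depends only on $(\beta,s')$. Represent $\kappa(b)$ by a finite complex of dimension $(k-1)(n-1)<j$. The term factors through the $j$-th homology of an open subset of this complex, so it vanishes.
- On $s'=1$, the map $\Phi_1$ depends only on $(\alpha,s)$. Since $\kappa(a)$ has degree $<j$, the term vanishes in the same way.
- On $s=1$, we have $\Phi_2=\chi(\beta,s')$ up to parametrization. The term is $\pm a\cdot b'$, where $b'\in H_0(P_{oo'}^{O(1)})$ has augmentation $\pm\langle\omega,\chi_*\kappa(b)\rangle\ne0$.
- On $s'=0$, the map $\Phi_2$ depends only on $(\alpha,s)$. The term is $\pm a'\cdot b$, where $a'\in H_{j-k(n-1)}(P_{oo'}^{t-\lambda_k+O(1)})$.

Thus $a\cdot b'=\pm a'\cdot b$ at level $t+O(1)$.

If $j<k(n-1)$, then $a'=0$. Otherwise $a'$ has degree zero. Its augmentation vanishes, because $a$ is zero in the full space and $b$ is not. By Lemma 2.1, $a'$ then dies at level $t-\lambda_k+O(1)$.

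In both cases $a\cdot b'$ dies at level $t+O(1)$. By Lemma 2.1 again, $b'$ is homologous at level $O(1)$ to a non-zero multiple of a meridian. Hence $a$ dies at level $t+O(1)$.

**Free loops.** Let $\Lambda_U$ be the set of loops with $\gamma(0)\ne o'$. Conjugation by round arcs trivializes the fibration $\Lambda\to S^n$ over the complement of either pole, with maps and homotopies adding $O(1)$ to lengths. By excision, the filtered groups $H_j(\Lambda_U^t)$ and $H_j(\Lambda^t,\Lambda_U^t)$ agree with $H_j(\Omega^t)$ and $H_{j-n}(\Omega^t)$, up to shifts of $t$ by $O(1)$.

Let $a\in H_j(\Lambda^t)$ vanish in $H_j(\Lambda)$. By the based case, its relative image dies at level $t+O(1)$. At that level $a$ comes from a class $a_1\in H_j(\Lambda_U^{t+O(1)})$. If $a_1$ vanishes in $H_j(\Lambda_U)$, the based case finishes the proof.

Otherwise $j=k(n-1)$ and $t\ge\lambda_k-O(1)$. The image of $a_1$ in $H_j(\Lambda_U)$ is then the boundary of a class in
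$$H_{j+1}(\Lambda,\Lambda_U)\cong H_{(k-1)(n-1)}(\Omega).$$
This class is represented at level $\lambda_{k-1}+O(1)\le t+O(1)$. Subtracting the boundary of such a representative from $a_1$ reduces us to the previous case. ∎

## 5. A Smith inequality

From now on $f$ is bumpy and has finitely many prime closed geodesics $c_1,\dots,c_N$. In this section $p$ is an odd prime and the coefficients are $\mathbb F=\mathbb F_p$. Thus $H^*(BG)=\mathbb F[u]$, with $\deg u=2$.

Let $\mu$ be the resonance constant for $\mathbb F$. Call $t>0$ *regular* if it is neither the length of a closed geodesic nor an element of $\mu\mathcal K$. If $t$ is regular, so is $t/p$.

### Localization

For $t\le\infty$ define the $\mathbb F[u]$-linear map
$$\psi:H_G^*(\Lambda^t)\to H^*(\Lambda^{t/p})\otimes\mathbb F[u]$$
as follows: restrict to $C_p$, restrict to its fixed set $F$, and set the degree-one generator of $H^*(BC_p)$ equal to zero. This map is natural in $t$.

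For finite regular $t$, the map $\psi$ becomes an isomorphism after inverting $u$. Indeed, the localization theorem [AP] gives this for $H_G^*(\Lambda^t)\to H_G^*(F)$.

Moreover, $F\times BC_p$ is a circle bundle over the Borel construction of $F$, with Euler class $pu=0$. Counting dimensions in the Gysin sequence shows that the Serre spectral sequence for $H_G^*(F)$ degenerates. So $H_G^*(F)\to H^*(F)\otimes\mathbb F[u]$ is a map of free modules which is the identity modulo $u$. It is therefore an isomorphism.

### Explicit cycles

Concatenating $k$ loops of the meridian family of Lemma 3.1 gives a $C_k$-equivariant map $Y_k=(S^{n-1})^k\to\Lambda$. It extends to
$$Z_k=G\times_{C_k}Y_k\to\Lambda .$$
For $k\in\mathcal K$, the manifold $Z_k$ is orientable, and $\Delta[Y_k]=k[Z_k]$ integrally. By §2, the classes $[Y_k]$ and $[Z_k]$, together with a point, form a basis of $H_*(\Lambda)$. Let $\eta_k,\zeta_k,1$ be the dual basis.

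**Lemma 5.1.**

(a) *In the Serre spectral sequence $H^*(\Lambda)\otimes\mathbb F[u]\Rightarrow H_G^*(\Lambda)$, we have $d_2\zeta_k=\pm ku\eta_k$ and $d_2\eta_k=0$. All later differentials vanish.*

(b) *Let $k\in\mathcal K$. If $\xi\in H^i_G(\Lambda)$ and $i<pk(n-1)$, then $\psi(\xi)$ has no component along $\eta_k$ or $\zeta_k$.*

*Proof.* (a) The differential $d_2$ is $u$ times the transpose of $\Delta$. After $d_2$, the only possible targets are $u^i$, $u^i\eta_{pk}$ and $u^i\zeta_{pk}$. These restrict to non-zero elements in the top row of the $C_p$-spectral sequence of a point, of $Y_{pk}$ and of $Z_{pk}$, respectively. The top row receives no differentials.

(b) Let $Z$ be $Y_{pk}$ or $Z_{pk}$. Its $C_p$-fixed set $F$ is the $p$-fold iterate of $Y_k$ or of $Z_k$.

Use the embedding $Y_{pk}\subset(\mathbb R^n)^{pk}$. It shows that $TZ$ is equivariantly a difference of bundles pulled back from a point or from the circle $G/C_{pk}$. Over $F$, their non-fixed parts split into complex eigenbundles, and complex bundles over a circle are trivial. So the $C_p$-equivariant Euler class of the normal bundle of $F$ is a non-zero multiple of a power of $u$.

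The localization formula now shows that $\int_F\xi$ is a multiple of $\int_Z\xi$. The latter vanishes because $i<\dim Z$. ∎

### A bounded monotone quantity

Choosing a cocycle for $u$ makes the Borel cochains $C_G^*(\Lambda^t)$ a differential graded $\mathbb F[u]$-module, naturally in $t$. For such a module $\mathcal A$, write $\bar H(\mathcal A)$ for the cohomology of the cone of multiplication by $u$. By the Gysin sequence, $\bar H(C^*_G(\Lambda^t))=H^*(\Lambda^t)$. If $H(\mathcal A)$ is finitely generated, then
$$\dim\bar H(\mathcal A)=\operatorname{rank}H(\mathcal A)+2\cdot\#\{\text{cyclic torsion summands of }H(\mathcal A)\}.\tag{5.1}$$

Let
$$\mathcal Y=(H^*(\Lambda)\otimes\mathbb F[u],\delta)\longrightarrow C_G^*(\Lambda)$$
be the minimal free (Hirsch–Brown) model [AP]. Its differential is divisible by $u$, so it lowers the degree in $H^*(\Lambda)$. Filtering by powers of $u$ gives the spectral sequence of Lemma 5.1.

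Let $E_t\subset H^*(\Lambda)$ be spanned by $1$ and by the $\eta_k,\zeta_k$ with $k\mu<t$. Then $\mathcal Y_t=E_t\otimes\mathbb F[u]$ is a subcomplex. For regular $s,t$ put
$$\mathcal D(s,t)=\operatorname{Cone}\bigl(\mathcal Y_s\to C_G^*(\Lambda^t)\bigr),\qquad \mathcal D_t=\mathcal D(t,t),\qquad g(t)=\dim\bar H(\mathcal D_t).$$
Thus $g(t)$ is the sum of the dimensions of the kernel and the cokernel of $E_t\to H^*(\Lambda^t)$.

**Proposition 5.2.** *The function $g$ is bounded, and $g(t)\ge g(t/p)$ for every regular $t$. If equality holds, then $H(\mathcal D_t)$ is a free $\mathbb F[u]$-module.*

*Proof.* By Proposition 4.1 there is a constant $C$ such that the kernel of $H_*(\Lambda^t)\to H_*(\Lambda)$ has dimension at most $\dim H_*(\Lambda^{t+C},\Lambda^t)$. This is bounded in $t$, since there are finitely many prime closed geodesics. Dually, the cokernel of $H^*(\Lambda)\to H^*(\Lambda^t)$ has bounded dimension.

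By resonance, after enlarging $C$, the classes $\eta_k,\zeta_k$ restrict non-trivially to $\Lambda^t$ if $k\mu<t-C$, and trivially if $k\mu>t+C$. They have distinct degrees. So $g$ is bounded.

By Lemma 5.1(a), the third page of the spectral sequence of $\mathcal Y_t$ injects into that of $\mathcal Y$. It therefore degenerates as well. Hence $H(\mathcal Y_t)$ has rank
$$1+2\,\#\{k\in\mathcal K:\ p\mid k,\ k\mu<t\}=\dim E_{t/p}.$$
It is generated in degrees $\le k_t(n-1)+1$, where $k_t$ is the largest integer with $k_t\mu<t$.

If $k\mu>t/p$, then $pk(n-1)>k_t(n-1)+1$. By Lemma 5.1(b), $\psi$ therefore maps the image of $H(\mathcal Y_t)$ in $H^*_G(\Lambda)$ into $E_{t/p}\otimes\mathbb F[u]$.

By localization, $H_G^*(\Lambda^t)$ has rank $\dim H^*(\Lambda^{t/p})$. Also, the rank of $H(\mathcal Y_t)\to H_G^*(\Lambda^t)$ is at most the rank $\rho$ of $E_{t/p}\to H^*(\Lambda^{t/p})$. Consequently
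$$\operatorname{rank}H(\mathcal D_t)\ge\dim E_{t/p}+\dim H^*(\Lambda^{t/p})-2\rho=g(t/p).$$
Now apply (5.1). ∎

## 6. Proof of Theorem C

### An estimate on long intervals

We consider two kinds of *events*.

- A closed geodesic $c_i^r$ has time $r\ell(c_i)$, multiplicity $r$, degree $\operatorname{ind}c_i^r$, and slope $\alpha_i=\hat\imath(c_i)/\ell(c_i)$.
- A number $k\in\mathcal K$ has time $k\mu$, multiplicity $k$, degree $k(n-1)$, and slope $\alpha_0=(n-1)/\mu$.

By (2.1), an event of slope $\alpha$ at time $\tau$ has degree within $n-1$ of $\alpha\tau$.

The class $[Y_k]$ first appears at a closed geodesic of length $k\mu+O(1)$ and of index $k(n-1)$ or $k(n-1)-1$. Letting $k\to\infty$ shows that $\alpha_0\in\{\alpha_1,\dots,\alpha_N\}$. In particular, $1/\mu$ is bounded independently of $p$.

For each time $\tau$, define a polynomial in a variable $w$ by
$$Q_\tau=\sum_{\gamma\text{ good},\ \ell(\gamma)=\tau}w^{\operatorname{ind}\gamma}\;-\sum_{k\in\mathcal K,\ k\mu=\tau}w^{k(n-1)}.$$
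Let $P_t(w)$ be the Poincaré polynomial of $\bar H(\mathcal D_t)$. Let $\|\cdot\|$ denote the sum of the absolute values of the coefficients.

The function $g$ attains its maximum $g_0$ on some interval $(a,b)$ of regular values. Put $I_h=(p^ha,p^hb)$ for $h\ge1$. For regular $t\in I_h$, Proposition 5.2 gives $g(t)=g(t/p)=g_0$. So $H(\mathcal D_t)$ is free, with Poincaré series $P_t/(1-w^2)$.

Let $\tau\in I_h$ be the time of an event, and let $s<\tau<t$ be close to $\tau$. Suppose first that no event at $\tau$ has multiplicity divisible by $p$. Consider the natural maps
$$\mathcal D_t\longrightarrow\mathcal D(t,s)\longleftarrow\mathcal D_s .$$
Their cones are $C_G^*(\Lambda^t,\Lambda^s)[1]$ and $(\mathcal Y_t/\mathcal Y_s)[1]$. Both have finite-dimensional cohomology. Its Poincaré polynomial is $w^{-1}$ times the first, respectively the second, sum in $Q_\tau$.

The kernels of the two maps on cohomology are thus torsion. Since their sources are free, both maps are injective. Computing the Poincaré series of $H(\mathcal D(t,s))$ in two ways gives
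$$(1-w^2)Q_\tau=w(P_s-P_t).\tag{6.1}$$

At the remaining times, the two sides of (6.1) differ by at most $4(N+1)$ in norm. Indeed, there are at most $N+1$ simultaneous events, and each contributes at most $2$ to the norm of either side. The number of such times in $I_h$ is at most
$$\frac{|I_h|}{p}\Bigl(\frac1\mu+\sum_i\frac1{\ell(c_i)}\Bigr)+N+1 .$$

Summing over $\tau$ makes the right side of (6.1) telescope. We obtain
$$\Bigl\|(1-w^2)\sum_{\tau\in I_h}Q_\tau\Bigr\|\le\frac{C_0}{p}|I_h|+C_1(p),\tag{6.2}$$
where $C_0$ is independent of $p$ and $h$, and $C_1(p)$ is independent of $h$.

Suppose that some $\hat\imath(c_i)$ is zero. Then the constant coefficient on the left of (6.2) is at least $|I_h|/\ell(c_i)-1$. Taking first $p$ large and then $h$ large gives a contradiction. So all mean indices are positive, and all $M_j$ are finite.

### Recurrence

Let $M_j(c_i)$ be the number of good iterates of $c_i$ of index $j$. It is zero for $j<0$.

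**Lemma 6.1.** *Fix $J\ge1$. There is an infinite set of multiples $d$ of $2(n-1)$, with bounded gaps, having the following property. For each such $d$ there are even integers $R_i$ with $|\operatorname{ind}c_i^{R_i}-d|\le n-1$ and*
$$M_{d+j}(c_i)=M_j(c_i)+M_{-j}(c_i)+\epsilon_{ij}\qquad(|j|\le J).$$
*Here $\epsilon_{ij}=1$ if $c_i^{R_i}$ is good of index $d+j$, and $\epsilon_{ij}=0$ otherwise.*

*Proof.* Let $\theta_{il}$ be the numbers in (2.1) for $c_i$. Take the large multiples $d$ of $2(n-1)$ for which all the numbers $d/(2\hat\imath(c_i))$ and $d\theta_{il}/\hat\imath(c_i)$ lie within $\delta$ of integers. These $d$ have bounded gaps, by recurrence of translations on a torus.

Let $R_i$ be the even integer nearest to $d/\hat\imath(c_i)$. Then $R_i\hat\imath(c_i)-d$ is $O(\delta)$, and so is the distance of each $R_i\theta_{il}$ from $\mathbb Z$. For small $\delta$, (2.1) gives the bound on $\operatorname{ind}c_i^{R_i}$.

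Choose $r_1$ with $r_1\hat\imath(c_i)>J+n$ for all $i$. For $r>r_1$, neither $c_i^r$ nor $c_i^{R_i\pm r}$ contributes to the formula. For $1\le r\le r_1$, (2.1) shows that the integer
$$\operatorname{ind}c_i^{R_i\pm r}-(d\pm\operatorname{ind}c_i^r)$$
is $O(\delta)$, and hence zero for small $\delta$. Since $R_i$ is even, $c_i^{R_i\pm r}$ is good exactly when $c_i^r$ is. ∎

### End of the proof

Suppose that $M_{j+2}-\beta_{j+2}\ne M_j-\beta_j$ for some $j\ge n$. Apply Lemma 6.1 with $J=j+2$. Let $\Gamma$ bound the gaps between the resulting integers $d$. The number $\Gamma$ does not depend on $p$.

Fix $p$. For a slope $\alpha$, let $m_i^\alpha$ be the number of good closed geodesics of slope $\alpha$ and index $i$, reduced by $\beta_i$ if $\alpha=\alpha_0$. Then $M_i-\beta_i=\sum_\alpha m_i^\alpha$. So $m^\alpha_{j+2}\ne m_j^\alpha$ for some $\alpha$. Since $j\ge n$, Lemma 6.1 gives
$$m^\alpha_{d+j+2}\ne m^\alpha_{d+j}\qquad\text{for all these }d.$$

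Shrink $(a,b)$ so that its multiples by distinct slopes are disjoint. If $[i-n,i+n]\subset\alpha I_h$, then the coefficient of $w^i$ in $\sum_{\tau\in I_h}Q_\tau$ is $m_i^\alpha$. So the left side of (6.2) is at least
$$\frac{\min_i\alpha_i}{\Gamma}\,|I_h|-O(1)$$
as $h\to\infty$. For large $p$ this contradicts (6.2).

Thus $M_j-\beta_j$ has period $2$ for $j\ge n$, and so has $M_j-b_j=q_j+q_{j-1}$. If its two values differed, one of the sequences $q_{2j}$ and $q_{2j+1}$ would tend to $-\infty$. So $M_j-b_j$ is a constant $m\ge0$ for $j\ge n$. ∎

## 7. Proof of Theorem B

We may assume that the number $N$ of prime closed geodesics is finite, so that Theorem C applies.

**Lemma 7.1.** *Let $c$ be a prime closed geodesic for which $j\mapsto M_j(c)$ is eventually periodic. Then $\operatorname{ind}c^r=r\hat\imath(c)$ for all good iterates. In particular, $M_j(c)\le1$ for all $j$.*

*Proof.* The average of $M_j(c)$ is $1/\hat\imath(c)$ or $1/(2\hat\imath(c))$. Hence $\hat\imath=\hat\imath(c)$ is rational. Let $\theta=(\theta_1,\dots,\theta_e)$ be as in (2.1). We may assume that $e\ge1$.

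Choose an even $R>0$ such that $d=R\hat\imath$ is a multiple of the period, and such that the closure $\mathbb T$ of $\mathbb ZR\theta$ in $(\mathbb R/\mathbb Z)^e$ is connected. Each coordinate $\varphi_l$ is a non-trivial character of the torus $\mathbb T$.

Let $r$ range over $\mathbb Z$ if all iterates are good, and over the odd integers otherwise. Define
$$\iota_r(\varphi)=r\hat\imath+\sum_l\bigl(1-2\{\varphi_l+r\theta_l\}\bigr),\qquad
W_r=\bigcup_l\{\varphi\in\mathbb T:\varphi_l=-r\theta_l\}.$$
Each $W_r$ is a finite union of hypersurfaces.

For large $k$ we have $\iota_r(kR\theta)=\operatorname{ind}c^{kR+r}-kd$, and these points $kR\theta$ are dense in $\mathbb T$. So $\iota_r$ is integer-valued and locally constant off $W_r$.

For each $j$, the count $\#\{r:\iota_r(\varphi)=j\}$ involves only finitely many $r$. At $\varphi=kR\theta$ it equals $M_{j+kd}(c)$, which is independent of $k$ for large $k$. The count is therefore constant off the corresponding sets $W_r$.

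For $r\ne r'$, the sets $W_r$ and $W_{r'}$ share no hypersurface. Otherwise two coordinates would satisfy $a\varphi_l=a'\varphi_{l'}$ on $\mathbb T$, with non-zero integers $a,a'$. Evaluating at $R\theta$ and on the common hypersurface would give
$$aR\theta_l\equiv a'R\theta_{l'},\qquad ar\theta_l\equiv a'r'\theta_{l'}\pmod1 .$$
Hence $aR(r-r')\theta_l\in\mathbb Z$, which is impossible.

So when $\varphi$ crosses $W_r$ at a generic point, no other relevant $\iota_{r'}$ changes. Since the counts are constant, $\iota_r$ does not change either. Thus $\iota_r$ is constant off $W_r$, and equals its mean value $r\hat\imath$. For $r\ge1$, evaluate at $0\notin W_r$. ∎

Let $N_+$ be the number of prime closed geodesics whose index has the parity of $n-1$, and put $N_-=N-N_+$.

If one of the two parity classes contains exactly one prime closed geodesic, Theorem C shows that it satisfies the hypothesis of Lemma 7.1. For large $j$ we have $M_j=m$ when $j\equiv n$, and $M_j\ge m+1$ when $j\equiv n-1\pmod 2$. Therefore
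$$N_-\ge\min(m,2),\qquad\text{and}\qquad N_+\ge2\ \text{ if } m\ge1.\tag{7.1}$$

Apply Lemma 6.1 with $J=n-1$ and a large $d$. Put $\epsilon_j=\sum_i\epsilon_{ij}$. By Theorem C,
$$\epsilon_j=b_{d+j}+m-M_j-M_{-j}\qquad(|j|\le n-1).\tag{7.2}$$
The values of $b_j$ in §2 and the Morse inequalities (2.2) give
$$\sum_{|j|\le n-1}(-1)^{n-1-j}b_{d+j}=A_n+2,\qquad \sum_{j=0}^{n-1}(-1)^{n-1-j}M_j=1+q_{n-1}.$$
They also give $q_{n-1}\le q_{n-1}+q_n=m$.

Each prime closed geodesic contributes to at most one $\epsilon_j$, and then $j$ has the parity of its index. Hence
$$N_+\ge\sum_{|j|\le n-1}(-1)^{n-1-j}\epsilon_j=A_n+m-2q_{n-1}\ge A_n-m.\tag{7.3}$$

If $m\le2$, then (7.1) and (7.3) give $N\ge A_n\ge4$. If $m\ge3$, then (7.1) gives $N\ge4$. This proves part 1.

For part 2, let $n\ge5$ be odd and $M_0=0$. If $m\le2$, then $N\ge n+1\ge(n+7)/2$. If $m\ge3$, then (7.2) gives $N_+\ge\epsilon_0=m+2$. Together with (7.3), this gives $N_+\ge(n+3)/2$. Since $N_-\ge2$, we get $N\ge(n+7)/2$. ∎
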